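# Bounds on the Vacuum Entanglement of Distant Regions and Its Decay Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vacuum of a quantum field is entangled between any two regions. Replica calculations in conformal field theory predict that the negativity of two distant regions falls faster than every power of their distance, yet the general rigorous bounds are power laws. In this article, we prove the prediction for bounded regions of any shape, in every dimension, and in every conformal field theory with a finite partition function. The state is in fact separable up to a correction smaller than every power, so the relative entropy of entanglement and Bell violations obey the same bound. We also prove that the negativity decays at most exponentially, at a rate set by the smallest scaling dimension, and that this rate is exact for free bosons. For two balls of diameter $D$ at distance $r$ in three dimensions, the negativity is $\exp[-(\pi j_{0,1}+o(1))r/D]$ for the massless scalar field and $\exp[-(\pi j_{1,1}+o(1))r/D]$ for the electromagnetic field, where $j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$.

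## I. Introduction

Two regions of space share entanglement in the vacuum, however far apart they lie [1]. The amount left at a large distance $r$ is poorly understood outside free fields and special geometries. In a conformal field theory (CFT), correlations fall as powers of $r$, and so do the general rigorous upper bounds on entanglement known to us [2]. Here we prove that the state of two bounded regions is separable up to a correction smaller than every power of $1/r$. We also prove that their negativity is at least $e^{-Cr}$, with an explicit $C$. This constant is exact for free bosons, and the decay is also exponential for free fermions and their interacting subtheories. For other CFTs, we do not determine where the decay lies between our two bounds.

Our strategy comes from the bounds of Kuang, Miller, and Miller on wave communication [3]. They use domain monotonicity to replace two arbitrary domains by a concentric core and shell. Symmetry then splits the coupling into explicit channels, whose strengths they compare with a sum rule. We apply this strategy to the vacuum state. The channels become the eigenstates of the conformal Hamiltonian, and the sum rule becomes the partition function.

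The most studied measure in this setting is the negativity [4]. Computations on critical chains found that it decays exponentially [5, 6]. Calabrese, Cardy, and Tonni then predicted, by analytic continuation in a replica number, that it falls faster than every power in two-dimensional CFTs [7]. The same behavior has been argued in higher dimensions [8]. For the free scalar field, Klco and Savage extracted exponential rates in two and three space dimensions from lattice data [9]. An analytic formula showing exponential decay is available for the free chiral current [10]. To our knowledge, the general prediction has not been proved, and the rates of Ref. [9] have not been derived.

A small negativity leaves room for bound entanglement, which the relative entropy of entanglement would detect. Takayanagi, Ugajin, and Umemoto asked how small this quantity can be relative to the mutual information, which decays as a power [11]. Their perturbative analysis allowed the two to be comparable. From below, Reznik, Retzker, and Silman obtained a negativity of order $e^{-Cr^2}$ for the free scalar field [12].

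The closest earlier result is that of Hollands and Sanders [2]. Building on Buchholz, D'Antoni, and Longo [13], they bound the relative entropy of entanglement by the logarithm of a partition function. That estimate counts the full strength of every channel as entanglement, so the strongest channel produces a power law. We show that any fixed number of channels can be absorbed into a separable state, up to a much smaller error. Two familiar ideas enter: small bounded perturbations of a maximally mixed state are separable [14], and scaling fields can be recovered by shrinking bounded observables [15].

This leaves three questions. Does entanglement always decay faster than a power? How much must survive? What are the exact rates for free fields? We take them in this order.

## II. Correlation channels of the vacuum

Two known facts underlie our bounds: entanglement is monotone in the regions, and the vacuum correlations between a core and a shell have an explicit singular-value decomposition.

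We work with a conformal net in $d\ge1$ space dimensions [16], counting chiral theories as $d=1$. Each region $A$ of compactified space carries a von Neumann algebra $\mathcal A(A)$ of observables on a Hilbert space $\mathcal H$. The algebras grow with the region and commute for disjoint regions. They are covariant under a positive-energy unitary representation of the universal cover of the conformal group. The vacuum $\Omega$ is invariant, and is cyclic for the algebra of each ball.

Let $L$ be the conformal Hamiltonian, whose eigenvalues are the scaling dimensions. Our only further assumptions are

$$
\ker L=\mathbb C\Omega\neq\mathcal H,\qquad Z(\beta)=\operatorname{tr}e^{-\beta L}<\infty\ \text{ for some }\beta>0. \tag{1}
$$

We write $\Omega,\psi_1,\psi_2,\dots$ for an orthonormal eigenbasis, with nonzero eigenvalues $h=E_1\le E_2\le\cdots$.

The joint state of disjoint regions $A$ and $B$ is $\omega(a\otimes b)=\langle\Omega,ab\,\Omega\rangle$. A functional is *separable* if it is a norm-convergent sum of products of positive normal functionals. The *robustness of entanglement* [17] is

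$$
\mathcal R=\inf\{\sigma(1):\ \sigma\text{ and }\omega+\sigma\text{ are separable}\}. \tag{2}
$$

Unital completely positive maps $\Phi,\Psi$ from matrix algebras into $\mathcal A(A),\mathcal A(B)$ extract a density matrix $\rho=\omega\circ(\Phi\otimes\Psi)$. The *negativity* $\mathcal N$ is the supremum, over all such maps, of the trace of the negative part of the partial transpose $\rho^\Gamma$. For finite systems this is the usual negativity.

The robustness controls the other measures:

$$
\mathcal N\le\mathcal R,\qquad E_R\le\log(1+\mathcal R),\qquad |\langle\mathrm{CHSH}\rangle|\le2+4\mathcal R. \tag{3}
$$

Here $E_R$ is the relative entropy of entanglement, and CHSH is the Bell expression with classical bound 2. All three follow by writing $\omega=(\omega+\sigma)-\sigma$. Both terms have positive partial transpose and obey the classical Bell bound, and $\omega\le\omega+\sigma$.

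Separable decompositions restrict to subalgebras, and maps into a subalgebra are maps into the full algebra. Hence $\mathcal R$ and $\mathcal N$ cannot decrease when either region grows. Enclosing balls give upper bounds, and inscribed balls give lower bounds.

Consider disjoint balls with radii $R_A,R_B$ and centers a distance $r$ apart. A conformal map sends them to the core $|x|<e^{-\ell}$ and the shell $|x|>1$, where

$$
\cosh\ell=\frac{r^2-R_A^2-R_B^2}{2R_AR_B},\qquad\text{so that}\quad e^{\ell}\sim\frac{r^2}{R_AR_B}\ \text{ as }r\to\infty. \tag{4}
$$

It therefore suffices to study the core–shell quantities $\mathcal R(\ell)$ and $\mathcal N(\ell)$.

Let $\mathcal M$ be the algebra of the unit ball. Its modular operator $\Delta$ and conjugation $J$ satisfy $J\Delta^{1/2}a\Omega=a^*\Omega$. By Ref. [16], the shell algebra is $J\mathcal MJ$, and $\Delta=e^{2\pi K}$ for a conformal generator $K$:

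$$
K=\tfrac12(L_++L_-),\qquad[L,L_\pm]=\pm L_\pm,\qquad[L_-,L_+]=2L. \tag{5}
$$

Let $T_u:\mathcal M\to\mathcal M$ be the endomorphism induced by the dilation $x\mapsto e^{-u}x$, and put $\Xi a=\Delta^{1/4}a\Omega$. The identity of Ref. [13] states that

$$
\Xi\,T_u(a)=e^{-uL}\,\Xi a\qquad(a\in\mathcal M,\ u\ge0). \tag{6}
$$

Modular theory gives $\|\Xi a\|\le\|a\|$, $\Xi a^*=J\Xi a$, and the density of $\Xi\mathcal M$ in $\mathcal H$. With Eq. (6), these show that $J$ commutes with $L$.

We label core observables as $T_\ell(a)$ and shell observables as $Jb^*J$, with $a,b\in\mathcal M$. Both labelings are linear isometries that preserve positivity in both directions, so they preserve separability. By Eq. (6), the state becomes

$$
\omega(a\otimes b)=\langle\Xi b^*,e^{-\ell L}\,\Xi a\rangle. \tag{7}
$$

Each eigenvector $\psi_n$ is thus a channel of strength $e^{-\ell E_n}$. Including the vacuum, the strengths sum to $Z(\ell)$.

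If $J\psi=\psi$, the functional $\varphi_\psi(a)=\langle\psi,\Xi a\rangle$ is normal and Hermitian, with norm at most $\|\psi\|$. Write $\psi_n=\psi_{n1}+i\psi_{n2}$ with $J\psi_{nk}=\psi_{nk}$. Averaging the expansions of Eq. (7) in the bases $\psi_n$ and $J\psi_n$ gives, for $\ell\ge\beta$,

$$
\omega=\varphi_\Omega^{\otimes2}+\sum_{n\ge1}\sum_{k=1,2}e^{-\ell E_n}\varphi_{\psi_{nk}}^{\otimes2}. \tag{8}
$$

## III. Entanglement bounds

We now derive upper and lower bounds for every theory satisfying Eq. (1). Both rely on approximating channels by bounded observables.

### A. Upper bounds

If $X\in\mathcal M$ is positive, then $\varphi_{\Xi X}(a)=\langle\Omega,JXJ\,a\,\Omega\rangle$ is a positive functional, because $JXJ$ commutes with $\mathcal M$. For any self-adjoint $X$ with $\|X\|\le1$, the functional

$$
\varphi_\Omega^{\otimes2}+\varphi_{\Xi X}^{\otimes2}=\tfrac12\varphi_{\Xi(1+X)}^{\otimes2}+\tfrac12\varphi_{\Xi(1-X)}^{\otimes2} \tag{9}
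$$

is therefore separable.

Suppose that operators $X_n\in\mathcal M$ satisfy

$$
\sum_{n\ge1}e^{-\ell E_n}\|X_n\|^2\le\tfrac12. \tag{10}
$$

Split $X_n=X_{n1}+iX_{n2}$ into self-adjoint parts, and replace each $\psi_{nk}$ in Eq. (8) by $\Xi X_{nk}$. The result is separable. Indeed, it is a convex combination of functionals of the form (9), with weights $e^{-\ell E_n}\|X_{nk}\|^2$, and the remaining weight on $\varphi_\Omega^{\otimes2}$.

Each replacement makes an error of the form

$$
\varphi_\psi^{\otimes2}-\varphi_\chi^{\otimes2}=\varphi_{\psi-\chi}\otimes\varphi_\psi+\varphi_\chi\otimes\varphi_{\psi-\chi}.
$$

A product $\alpha\otimes\alpha'$ of Hermitian normal functionals becomes separable when we add $\alpha_+\otimes\alpha'_-+\alpha_-\otimes\alpha'_+$, formed from their positive and negative parts. The added functional is separable, with mass at most $\|\alpha\|\|\alpha'\|$. Summing these masses, and using Cauchy–Schwarz in $k$, we find that Eq. (10) implies

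$$
\mathcal R(\ell)\le\sum_{n\ge1}e^{-\ell E_n}\,\delta_n(2+\delta_n),\qquad\delta_n=\|\psi_n-\Xi X_n\|. \tag{11}
$$

To construct the $X_n$, fix a cutoff $\Lambda$, and let $\Pi$ project onto the eigenvalues of $L$ that are at most $\Lambda$. The subspace $\Pi\,\Xi\mathcal M$ is dense in the finite-dimensional space $\Pi\mathcal H$, so it equals that space. For each $E_n\le\Lambda$, we can thus choose $Y_n\in\mathcal M$ with $\Pi\,\Xi Y_n=\psi_n$ *exactly*. The error in $\Xi Y_n$ lies entirely above the cutoff, where dilation suppresses it. By Eq. (6),

$$
X_n=e^{uE_n}T_u(Y_n)\quad\text{satisfies}\quad\|X_n\|=e^{uE_n}\|Y_n\|,\qquad\delta_n\le e^{-u(\Lambda-E_n)}\|Y_n\|. \tag{12}
$$

Given $N$, take $\Lambda=4N$ and $u=\ell/4$, and set $X_n=0$ when $E_n>\Lambda$. The finitely many $Y_n$ do not depend on $\ell$. The sum in Eq. (10) equals $\sum e^{-\ell E_n/2}\|Y_n\|^2$, which tends to zero, so Eq. (10) holds for large $\ell$.

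In Eq. (11), each channel below the cutoff contributes $O(e^{-N\ell})$. Those above it together contribute at most $3Z(\beta)e^{-4N(\ell-\beta)}$. Hence

$$
\mathcal R(\ell)=O(e^{-N\ell})\quad\text{as }\ell\to\infty,\ \text{for every }N. \tag{13}
$$

Domain monotonicity now gives our main result. **In every CFT satisfying Eq. (1), any regions contained in balls of radii $R_A$ and $R_B$ at distance $r$ obey**

$$
\boxed{\ \mathcal N\le\mathcal R\le C_N\left(\frac{R_AR_B}{r^2}\right)^{N}\ } \tag{14}
$$

**for every $N$ and all sufficiently large $r$.** Neither $C_N$ nor the required distance depends on the shapes inside the balls.

Equation (14) proves the prediction of Ref. [7]. By Eq. (3), the same decay holds for Bell violations and for the relative entropy of entanglement. The latter improves the power law of Ref. [2] to all orders, and excludes the possibility left open in Ref. [11].

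### B. Lower bounds

We use a quantitative form of the Hillery–Zubairy criterion [18]. Let $a$ and $b$ be contractions in the two regions. Put $a_0=1/\sqrt2$, $a_1=a/\sqrt2$, and $a_2=\sqrt{(1-a^*a)/2}$. Then $\Phi(|i\rangle\langle j|)=a_i^*a_j$ is unital and completely positive. Define $\Psi$ in the same way from $b$.

The expectation of $\rho^\Gamma$ in the unit vector $(|10\rangle-|01\rangle)/\sqrt2$ is

$$
\tfrac18\left(\|a\Omega\|^2+\|b\Omega\|^2-2\operatorname{Re}\langle\Omega,ab\,\Omega\rangle\right).
$$

Apply this to the core observable $T_\ell(a)$ and the shell observable $JaJ$. Equation (7) then gives, for every $a\in\mathcal M$,

$$
4\|a\|^2\,\mathcal N(\ell)\ge W(\Xi a),\qquad W(\xi):=\|e^{-\ell L/2}\xi\|^2-\|e^{-\pi K/2}\xi\|^2. \tag{15}
$$

We look for a positive direction of $W$. The vector $L_-\psi_1$ vanishes, since it is orthogonal to $\Omega$ and would have eigenvalue $h-1$. So $e_0=\psi_1$ generates a multiplet $e_j\propto L_+^je_0$ of unit vectors with $Le_j=(h+j)e_j$. For $\tau>0$, set

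$$
\varepsilon=2e^{-\ell/2},\qquad S=\tau/\varepsilon,\qquad P=\mathbf 1(K\le S).
$$

The multiplet can be realized on $L^2(\mathbb R,dt)$, with $\varepsilon K$ acting as multiplication by $t$. Section S1 of the Supplementary Material (SM) proves the norm convergence, as $\ell\to\infty$,

$$
v_j:=Pe^{\pi K/2}e^{-\ell L/2}e_j\ \longrightarrow\ w_j(t):=\frac{t^{h+j-1/2}}{\sqrt{j!\,\Gamma(2h+j)}}\,\mathbf 1_{(0,\tau)}(t). \tag{16}
$$

The operator $\mathcal I_{h,\tau}=\sum_j|w_j\rangle\langle w_j|$ on $L^2(0,\tau)$ has a modified Bessel function as its kernel:

$$
(\mathcal I_{h,\tau}F)(t)=\int_0^\tau I_{2h-1}\big(2\sqrt{tt'}\big)F(t')\,dt'. \tag{17}
$$

It is compact and its kernel is positive. Its norm increases continuously and strictly from 0 to $\infty$ with $\tau$. We define $\tau_h$ by $\|\mathcal I_{h,\tau_h}\|=1$.

Fix $\tau>\tau_h$. By density, there is a real $G\in C_c^\infty(0,\tau)$ such that $F=Gw_0$ satisfies $\langle F,\mathcal I_{h,\tau}F\rangle>\|F\|^2$. Put $g(s)=e^{\pi(s-S)}G(\varepsilon s)$ and $\xi=g(K)e_0$. Then $e^{-\pi K/2}\xi=e^{h\ell/2-\pi S}Gv_0$, and

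$$
W(\xi)=e^{h\ell-2\pi S}\Big(\sum_j|\langle v_j,Gv_0\rangle|^2-\|Gv_0\|^2\Big)\ge e^{-2\pi S} \tag{18}
$$

for large $\ell$. The inequality holds because, by Eq. (16) and Fatou's lemma, the bracket has a positive lower limit.

It remains to approximate $\xi$ by a bounded observable. Fix $\gamma>0$, and use Eq. (12) with $n=1$, $u=\gamma S/h$, and $\Lambda=h+7h/\gamma$. This gives $X\in\mathcal M$ with

$$
\|X\|=O(e^{\gamma S}),\qquad\|\Xi X-e_0\|=O(e^{-7S}).
$$

Write $g(s)=\int\hat g(\eta)e^{i\eta s}d\eta$, and define

$$
a=\int\hat g(\eta)\,e^{i\eta K}Xe^{-i\eta K}\,d\eta.
$$

The modular group preserves $\mathcal M$, so $a\in\mathcal M$, and $\Xi a=g(K)\Xi X$. The functions $g$ and $g'$ are bounded in $L^2$ uniformly in $\ell$. Hence $\|\hat g\|_1=O(1)$ and $\|a\|=O(e^{\gamma S})$.

Since $g$ is uniformly bounded and supported in $s\ge0$, we have $W(\Xi a)=W(\xi)+O(e^{-7S})$. As $7>2\pi$, Eqs. (15) and (18) give $\mathcal N(\ell)\ge c\,e^{-2(\pi+\gamma)S}$ with $c>0$.

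Letting $\gamma\downarrow0$ and $\tau\downarrow\tau_h$ gives our second result. **In every CFT satisfying Eq. (1), any regions containing balls of radii $R_A$ and $R_B$ at distance $r$ obey**

$$
\boxed{\ \mathcal N\ge\exp\left[-\big(\pi\tau_h+o(1)\big)\frac{r}{\sqrt{R_AR_B}}\right]\ }\qquad\text{as }r\to\infty. \tag{19}
$$

The rate depends on the theory only through its smallest nonzero scaling dimension.

## IV. Decay rates of free fields and their subtheories

For free fields, we can sharpen the upper bound to an exponential. The operators $L$ and $K$ are now second quantizations of one-particle operators [19, 20], for which we keep the same names. The one-particle space is a direct sum of multiplets. In this section, $e_n$ runs over all their basis vectors and $E_n$ denotes the one-particle energies, whose multiplicities grow polynomially. Section S1 of the SM shows that

$$
\langle e_n,e^{\theta K}e_n\rangle\le\left(\frac{2}{\cos(\theta/2)}\right)^{2E_n},\qquad|\theta|<\pi. \tag{20}
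$$

### A. Scalar and electromagnetic fields

Consider the massless scalar field in $d\ge2$, for which $h=(d-1)/2$, or the electromagnetic field in $d=3$, for which $h=2$. Fix $\tau<\tau_h$, and define $v_n$ from $e_n$ as in Eq. (16).

Equation (20) with $\theta=\pi-4\varepsilon$ gives the summable bound $\|v_n\|^2\le e^{4\tau}2^{-E_n}$ for large $\ell$. By dominated convergence, $\sum_n|v_n\rangle\langle v_n|$ tends in norm to a direct sum of operators $\mathcal I_{h',\tau}$ with $h'\ge h\ge\frac12$. Since $I_\nu$ decreases with $\nu\ge0$, the limit has norm $\|\mathcal I_{h,\tau}\|<1$.

Thus there is a fixed $\kappa<1$ with $\|e^{-\ell L/2}P\xi\|^2\le\kappa\|e^{-\pi K/2}\xi\|^2$ for large $\ell$. The inequality $(x+y)^2\le x^2/\kappa+y^2/(1-\kappa)$ then gives, on the one-particle space,

$$
W(\xi)\le\frac{1}{1-\kappa}\,\|e^{-\ell L/2}(1-P)\xi\|^2. \tag{21}
$$

By Sec. S2 of the SM, it suffices to bound the negativity of finitely many field modes in each region, uniformly in the modes. Write a complex linear combination of these fields as $T_\ell(a)+Jb^*J$, and put $\xi=\Xi a$ and $\zeta=\Xi b$. Equations (6) and (7) extend to such fields by closure.

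Let $\mathsf C$ be the symmetrized covariance form. Let $\mathsf D$ be the commutator form with its sign reversed in the shell, as partial transposition requires. Then

$$
\begin{aligned}
\mathsf C&=\langle\xi,\cosh(\pi K)\xi\rangle+\langle\zeta,\cosh(\pi K)\zeta\rangle+2\operatorname{Re}\langle\zeta,e^{-\ell L}\xi\rangle,\\
\mathsf D&=\langle\xi,\sinh(\pi K)\xi\rangle+\langle\zeta,\sinh(\pi K)\zeta\rangle.
\end{aligned} \tag{22}
$$

The eigenvalues of $\mathsf D$ relative to $\mathsf C$ are $\pm1/\nu_k$, where the $\nu_k$ are the symplectic eigenvalues of the partially transposed state. For a Gaussian state of finitely many modes, $\log(1+2\mathcal N)=\sum_{\nu_k<1}\log(1/\nu_k)$ [4].

Let $(\xi_k,\zeta_k)$ be $\mathsf C$-orthonormal eigenvectors for the eigenvalues $1/\nu_k>1$. Equation (22) gives $\mathsf D-\mathsf C\le W(\xi)+W(\zeta)$, so

$$
\log(1/\nu_k)\le1/\nu_k-1\le W(\xi_k)+W(\zeta_k).
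$$

Once $e^{-h\ell}\le\frac12$, the form $\mathsf C$ is at least half the sum of its first two terms. Bessel's inequality then gives, for every vector $f$,

$$
\sum_k\big(|\langle f,\xi_k\rangle|^2+|\langle f,\zeta_k\rangle|^2\big)\le4\,\langle f,\operatorname{sech}(\pi K)f\rangle.
$$

We apply this to $f=(1-P)e_n$ and use Eq. (21). For $s>S$ and $0<\theta<\pi$, we have $\operatorname{sech}(\pi s)\le2e^{-(\pi+\theta)S}e^{\theta s}$. Equation (20) now yields

$$
\log(1+2\mathcal N)\le\frac{8\,e^{-(\pi+\theta)S}}{1-\kappa}\sum_n\left(\frac{4e^{-\ell}}{\cos^2(\theta/2)}\right)^{E_n}. \tag{23}
$$

This bound does not depend on the chosen modes. For fixed $\theta$, the sum tends to zero as $\ell\to\infty$. Letting $\theta\uparrow\pi$ and $\tau\uparrow\tau_h$ matches Eq. (19). **For these fields, two balls have negativity**

$$
\boxed{\ \mathcal N=\exp\left[-\big(\pi\tau_h+o(1)\big)\frac{r}{\sqrt{R_AR_B}}\right]\ }\qquad\text{as }r\to\infty. \tag{24}
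$$

By monotonicity, this is also the optimal exponential bound for regions of arbitrary shape inside the balls.

Section S3 of the SM proves that $\tau_1=j_{0,1}/2$ and $\tau_2=j_{1,1}/2$. For equal balls of diameter $D$, the coefficient of $r/D$ in the exponent is $2\pi\tau_h$:

| Field | $h$ | $2\pi\tau_h$ | Lattice estimate [9] |
|---|---|---|---|
| Scalar, $d=2$ | $1/2$ | $\approx5.24$ | $5.29(4)$ |
| Scalar, $d=3$ | $1$ | $\pi j_{0,1}\approx7.555$ | $7.6(1)$ |
| Electromagnetic, $d=3$ | $2$ | $\pi j_{1,1}\approx12.04$ | — |

The first value is a numerical evaluation of Eq. (17). A single multiplet with $h=1$ is the chiral current treated in Ref. [10].

### B. Fermions, current algebras, and minimal models

Now take finitely many free massless fermion fields. The observables are the even operators, and $\mathcal H$ is the even part of Fock space. Its eigenbasis consists of the wedge products $\psi_I=\bigwedge_{n\in I}e_n$ over finite sets $I$ of even size, with energies $E_I=\sum_{n\in I}E_n$.

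Put $S=c\,e^{\ell/2}$ and $\hat e_n=\mathbf 1(|K|\le S)e_n$. Let $\mathsf a^*,\mathsf a$ be the creation and annihilation operators, and let $J_1^{\rm p}$ be the one-particle modular conjugation. The operator

$$
\phi_n=\mathsf a^*(e^{-\pi K/2}\hat e_n)+\mathsf a(J_1^{\rm p}e^{\pi K/2}\hat e_n)
$$

is a field localized in the unit ball [20]. By Wick's theorem, the normal-ordered product $X_I={:}\prod_{n\in I}\phi_n{:}$ lies in $\mathcal M$. It satisfies $\Xi X_I=\bigwedge_{n\in I}\hat e_n$.

For $S\ge1$, Eq. (20) with $\theta=\pm(\pi-1/S)$ gives $\|e^{\pm\pi K/2}\hat e_n\|^2\le3(6S)^{2E_n}$. Since $\|\mathsf a(f)\|=\|f\|$, we get $\|X_I\|^2\le\prod_{n\in I}12(6S)^{2E_n}$. Therefore

$$
\sum_{I\ne\emptyset}e^{-\ell E_I}\|X_I\|^2\le\prod_n\big(1+12(6c)^{2E_n}\big)-1,
$$

and Eq. (10) holds for a small fixed $c$.

Equation (20) with $\theta=\pm\pi/2$ gives $\|e_n-\hat e_n\|\le2\cdot3^{E_n}e^{-\pi S/4}$. Also $\delta_I\le1$ and $\delta_I\le\sum_{n\in I}\|e_n-\hat e_n\|$. For large $\ell$, Eq. (11) yields

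$$
\mathcal R(\ell)\le6\,e^{-\pi S/4}\sum_n(3e^{-\ell})^{E_n}\prod_m(1+e^{-\ell E_m})\le\exp\left(-\frac{\pi c}{4}e^{\ell/2}\right). \tag{25}
$$

This bound passes to every conformal subtheory, because its local algebras are subalgebras. Examples are the chiral $SU(n)_k$ current algebras [21] and all unitary chiral Virasoro minimal models [22]. Together with Eq. (19), it shows that in each of these theories both $-\log\mathcal N$ and $-\log\mathcal R$ lie between two positive multiples of $r$ at large distance.

## V. Extensions

Equations (14) and (19) place the entanglement of distant regions below every power law and above an explicit exponential. We close with the questions that they leave open.

The upper bound in a general interacting theory may also be exponential. Equation (13) has no explicit rate because we do not control the norms $\|Y_n\|$ as the cutoff grows. Section IV B shows how explicit bounded approximants lead to an exponential bound through Eq. (11).

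For free bosons, regions other than balls have rates bracketed by those of their inscribed and enclosing balls. Finding the exact dependence on shape would require bounding volumes beyond the core and shell.

Our results concern commuting observables in the continuum. They do not cover lattice cutoffs, or negativities defined with anticommuting operators. They also do not cover massive theories, where Eq. (6) is unavailable.

---

# Supplementary Material

## S1. Spectrum of the modular generator in a multiplet

This section proves Eqs. (16) and (20). In a multiplet of any lowest weight $h>0$, Eq. (5) gives

$$
L_+e_j=\sqrt{(j+1)(2h+j)}\,e_{j+1}.
$$

The standard factorization [23]

$$
e^{i\eta K}=e^{i\tanh(\eta/2)L_+}\,\cosh(\eta/2)^{-2L}\,e^{i\tanh(\eta/2)L_-}
$$

expresses $\langle e_j,e^{i\eta K}e_j\rangle$ as a finite sum, analytic for $|\operatorname{Im}\eta|<\pi$. A probability measure whose characteristic function is analytic in such a strip has exponential moments given by the continuation. Hence, for $|\theta|<\pi$,

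$$
\langle e_j,e^{\theta K}e_j\rangle=\cos(\theta/2)^{-2(h+j)}\sum_{m=0}^j\binom jm\binom{2h+j-1}{m}\sin^{2m}(\theta/2). \tag{S1}
$$

All terms are nonnegative. By Vandermonde's identity, the sum is at most $\binom{2h+2j-1}{j}\le4^{h+j}$. This proves Eq. (20).

For $j=0$, the characteristic function is $\cosh(\eta/2)^{-2h}$. Fourier inversion and Stirling's formula give the spectral density of $K$:

$$
\mu(s)=\frac{4^h|\Gamma(h+is)|^2}{2\pi\Gamma(2h)}\sim\frac{4^h}{\Gamma(2h)}|s|^{2h-1}e^{-\pi|s|}\qquad(|s|\to\infty). \tag{S2}
$$

The three-term recursion for $K$ shows that $e_j=p_j(K)e_0$. Here $p_j$ is a real polynomial of degree $j$, with leading coefficient $2^j\sqrt{\Gamma(2h)/(j!\,\Gamma(2h+j))}$. In the variable $t=\varepsilon s$, we therefore have

$$
v_j(t)=\varepsilon^{-1/2}(\varepsilon/2)^{h+j}\,p_j(t/\varepsilon)\sqrt{\mu(t/\varepsilon)\,e^{\pi t/\varepsilon}}\;\mathbf 1(t\le\tau).
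$$

The part $t\le\varepsilon$ has norm $O(\varepsilon^{h+j})$. On $\varepsilon<t\le\tau$, Eq. (S2) shows that $|v_j|$ is bounded by a constant multiple of $w_j$, and that $v_j\to w_j$ pointwise. Dominated convergence proves Eq. (16).

## S2. Reduction to finitely many bosonic modes

Consider a field in the ball that commutes with all fields in the ball. It creates a one-particle vector invariant under the modular group. Since $K$ has no one-particle eigenvectors by Sec. S1, the field vanishes. The commutator form is thus nondegenerate, and every finite set of fields lies in a system of finitely many canonical modes. The algebras of these systems form a directed family that generates the local algebra.

Let $\Phi$ be a unital completely positive map from the $n\times n$ matrices into the local algebra. Apply Kaplansky's density theorem to its Choi matrix. This gives a bounded net of completely positive maps $\Phi_\alpha$ into finite-mode algebras that converges strongly to $\Phi$.

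Put $Q_\alpha=\max(\Phi_\alpha(1),1)^{-1/2}$, which tends strongly to 1. The maps

$$
m\longmapsto Q_\alpha\Phi_\alpha(m)Q_\alpha+\frac{\operatorname{tr}m}{n}\big(1-Q_\alpha\Phi_\alpha(1)Q_\alpha\big)
$$

are unital and completely positive, and they also converge strongly to $\Phi$.

Doing the same for $\Psi$ shows that every extracted density matrix is a limit of density matrices extracted from finitely many modes. Negativity cannot increase under local operations [4]. Hence $\mathcal N$ is at most the supremum of the finite-mode Gaussian negativities.

## S3. Exact thresholds for $h=1$ and $h=2$

A positive eigenfunction of a compact operator with positive symmetric kernel belongs to its largest eigenvalue. It therefore suffices to find a positive eigenfunction of Eq. (17) with eigenvalue 1.

Let $m=2h-1\in\{1,3\}$, and let $\nu\ge0$ be an integer. The power series of the Bessel functions give the following Laplace transforms in $y$:

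$$
(t/y)^{m/2}I_m(2\sqrt{ty})\mapsto p^{m-1}\Big(e^{t/p}-\sum_{i<m}\frac{(t/p)^i}{i!}\Big),\qquad(y/\tau)^{\nu/2}J_\nu(2\sqrt{\tau y})\mapsto p^{-\nu-1}e^{-\tau/p}.
$$

Define $f_\nu(t)=(1-t/\tau)^{\nu/2}J_\nu\big(2\sqrt{\tau(\tau-t)}\big)$. Multiplying the transforms and evaluating the convolution at $\tau$ gives, for even $\nu\le m-1$,

$$
\int_0^\tau(t/y)^{m/2}I_m(2\sqrt{ty})\,f_\nu(y)\,dy=f_{m-1-\nu}(t)-\sum_{i<m}\frac{t^i}{i!}J_{\nu+1-m+i}(2\tau). \tag{S3}
$$

For $m=1$, take $f=f_0$. The right side is $f(t)-J_0(2\tau)$. At $2\tau=j_{0,1}$, it equals $f(t)$, which is positive on $(0,\tau)$.

For $m=3$, take $f=f_0+f_2$. Using $J_{-1}=-J_1$, $J_{-2}=J_2$, and $J_0(2\tau)+J_2(2\tau)=J_1(2\tau)/\tau$, the right side becomes

$$
f(t)-(1+t^2/2)\,J_1(2\tau)/\tau.
$$

At $2\tau=j_{1,1}$, this equals $f(t)$. The function is positive on $(0,\tau)$, because $f(0)=0$ and

$$
f'(t)=\left[(1-t/\tau)^{-1/2}-(1-t/\tau)^{1/2}\right]J_1\big(2\sqrt{\tau(\tau-t)}\big)>0.
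$$

In both cases, the left side of Eq. (S3) shows that $f(t)=O(t^m)$ near zero. Thus $t^{-m/2}f(t)$ is a positive, square-integrable eigenfunction of $\mathcal I_{h,\tau}$ with eigenvalue 1. This proves $\tau_1=j_{0,1}/2$ and $\tau_2=j_{1,1}/2$.
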